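\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prop}[lma]{Proposition}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{df}[lma]{Definition}
\newtheorem{rem}[lma]{Remark}
\newtheorem{eg}[lma]{Example}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dimRok}{\dim_{\mathrm{Rok}}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ca}{$C^*$-algebra}

\title[Freeness and Rokhlin dimension]{Freeness and Rokhlin dimension for $C^*$-algebras of finite nuclear dimension}
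\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which actions, partial or global, of a finite group on a separable \ca\ of finite nuclear dimension have finite Rokhlin dimension. They are exactly those for which no element of prime order is inner on an invariant subquotient, or weakly inner in a traceable factor representation. The Rokhlin dimension is then bounded in terms of the group and the nuclear dimension alone. We assume neither simplicity nor $\cZ$-stability, and nothing about traces or ideals.

For type I algebras, the condition is freeness of the action on the primitive ideal space. We also deduce that, on algebras of finite nuclear dimension, finiteness of the Rokhlin dimension passes to extensions and is detected by the subgroups of prime order.
\end{abstract}

\maketitle

\section{Introduction}

The classical Rokhlin lemma converts freeness, which can be checked one point at a time, into a decomposition of the whole space into towers. For finite groups acting on \ca s, a flexible notion of tower is provided by the \emph{Rokhlin dimension}. It was introduced by Hirshberg, Winter and Zacharias \cite{HWZ}, and extended to partial actions by Abadie, Gardella and Geffen \cite{AGG}. Once towers are available, finite nuclear dimension passes to the crossed product. However, the towers must be approximately central in norm, and their number must not depend on the precision. The basic problem of the theory is to decide when they exist.

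Answers are known at two ends of the class of algebras of finite nuclear dimension. On a finite-dimensional space, finite Rokhlin dimension is equivalent to freeness; see \cite{HP,Gar17} for global actions and Theorem~C in \cite{AGG} for partial ones. These proofs rest on covering dimension. On simple $\cZ$-stable algebras the relevant condition is strong outerness; see \cite{GHS} for Kirchberg algebras, \cite{GHV} for finite algebras under restrictions on the traces, and \cite{Liao} for the integers. Here the proofs rest on tensorial absorption and comparison. The restrictions on traces needed for equivariant $\cZ$-stability have recently been removed \cite{OAI1,Gar26}.

Neither method reaches a general algebra of finite nuclear dimension. Such an algebra is $\cZ$-stable precisely when it has no elementary subquotients \cite{RT,OAI3}. Moreover, elementary and non-elementary subquotients may be so interlaced that no composition series separates them, as in the \ca\ of the discrete Heisenberg group. In this work we solve the problem for the entire class.

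We call an automorphism of prime order \emph{free} if it is not inner on any nonzero invariant subquotient, and not weakly inner in any traceable factor representation. A partial action is \emph{free} if each group element of prime order is free on the ideal where all its powers are defined; see Definition~\ref{df:free}. For commutative algebras this is ordinary freeness, and for simple unital algebras it is strong outerness.

\begin{thmintro}(Theorem~\ref{thm:main})
Let $\alpha$ be a partial action of a finite group $G$ on a separable \ca\ $A$ with $\dimnuc(A)<\infty$. Then $\dimRok(\alpha)<\infty$ if and only if $\alpha$ is free. In this case, $\dimRok(\alpha)$ is bounded by a constant depending only on $G$ and $\dimnuc(A)$.
\end{thmintro}

To our knowledge, this is new even for global actions of $\mathbb Z_2$. The constant is not effective. The assumption on the nuclear dimension cannot be dropped, and the towers cannot be required to commute; see Example~\ref{eg:sharp}. In the type I case, the criterion is purely topological.

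\begin{thmintro}(Corollary~\ref{cor:typeI})
A partial action of a finite group on a separable type I \ca\ of finite nuclear dimension has finite Rokhlin dimension if and only if the induced partial action on the primitive ideal space is free.
\end{thmintro}

The main technical step behind Theorem~C of \cite{AGG} is a permanence result for extensions, whose proof uses commutativity in an essential way. Since freeness is a pointwise condition, we obtain a noncommutative version.

\begin{thmintro}(Corollary~\ref{cor:perm})
For partial actions of finite groups on separable \ca s of finite nuclear dimension, finiteness of the Rokhlin dimension passes to equivariant extensions and is detected by the subgroups of prime order. The crossed product of a free partial action on such an algebra has finite nuclear dimension.
\end{thmintro}

In Section~2 we reduce Theorem~A to global actions. The rest of the proof takes place in the central sequence algebra $D$ of $A$, and has three steps.
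\begin{itemize}
\item[Step 1:] Show that $G$ acts freely on the characters of $D$ (Section~3).
\item[Step 2:] Show that no $g\neq1$ acts trivially on a nonzero quotient of $D$ (Section~4).
\item[Step 3:] Write the unit of $D$ \emph{exactly} as a finite sum of positive elements that are orthogonal to their translates (Section~5).
\end{itemize}
The difficulty throughout is to keep the number of elements bounded. Near a character, we achieve this by ordering the blocks of a finite-dimensional approximation. Away from the characters, commuting copies of an invariant element supply as much randomness as we need. The two regimes cannot be separated, and the key point is Proposition~\ref{prop:dichotomy}, which handles all transitions between them with a fixed number of unitaries.

Several ingredients are borrowed. Lemma~\ref{lma:frames} is a form of a construction of Robert and Tikuisis \cite{RT}. The summation in Theorem~\ref{thm:towers} adapts a technique of Fack \cite{Fack}. Spreading out spectral distributions by means of commuting copies is the main theme of \cite{OAI1,Gar26}, and the strength of the absence of characters in $D$ is shown in \cite{OAI2}. No result from the preprints \cite{OAI1,OAI2,OAI3,Gar26} is used in the proofs.

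\section{Freeness and Rokhlin dimension}

Throughout, $G$ is a finite group and tensor products are maximal. Ideals are closed unless called algebraic. We write $|x|^2=x^*x$, and $\her(x)=\overline{xAx}$ for $x\geq0$. We denote by $\Comm(A)$ the ideal generated by the commutators, which is the intersection of the kernels of the characters. Traces take values in $[0,\infty]$ unless called tracial states.

\begin{df}\label{df:Rdim}(\cite[Definition~2.1]{AGG})
A partial action $\alpha=((A_g),(\alpha_g))_{g\in G}$ on $A$ satisfies $\dimRok(\alpha)\leq d$ if for every finite $F\subseteq A$ and $\ep>0$ there are positive contractions $f_g^{(j)}\in A_g$, for $g\in G$ and $j=0,\ldots,d$, such that the following hold up to $\ep$, for all $a,b\in F$ and all indices:
\begin{enumerate}
\item $\alpha_g(f_h^{(j)}x)a\approx f_{gh}^{(j)}\alpha_g(x)a$ for $x\in F\cap A_{g^{-1}}$;
\item $f_g^{(j)}f_h^{(j)}a\approx0$ for $g\neq h$;
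\item $\sum_{j,g}f_g^{(j)}a\approx a$;
\item $f_g^{(j)}ba\approx bf_g^{(j)}a$.
\end{enumerate}
\end{df}

A factor representation $\pi$ is \emph{traceable} if $\pi(A)''$ is semifinite and $\pi(A)$ contains a nonzero positive element of finite trace.

\begin{df}\label{df:free}
Let $p$ be a prime. An automorphism $\gamma$ of $A$ with $\gamma^p=\mathrm{id}$ is \emph{free} if:
\begin{itemize}
\item[(F1)] there are no invariant ideals $J\subsetneq I$ such that $\gamma$ is implemented on $I/J$ by a unitary multiplier;
\item[(F2)] there is no traceable factor representation $\pi$ such that $\pi\circ\gamma=\Ad(u)\circ\pi$ for a unitary $u\in\pi(A)''$.
\end{itemize}
A partial action $\alpha$ is \emph{free} if, for every $g\in G$ of prime order, $\alpha_g$ is free on the ideal $A_{\langle g\rangle}=\bigcap_{h\in\langle g\rangle}A_h$.
\end{df}

\begin{rem}\label{rem:perm}
Freeness passes to invariant ideals, quotients and extensions. Indeed, an inner automorphism is inner on every ideal and quotient. Also, a traceable factor representation either vanishes on a given ideal, or restricts to a traceable representation of it with the same weak closure.
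\end{rem}

Let $A$ be separable, and fix a free ultrafilter $\omega$ on $\N$. Kirchberg's central sequence algebra \cite{Kir} is the unital \ca
\[F_\omega(A)=(A_\omega\cap A')/\{x\colon xA=0\}.\]
Multiplication gives a homomorphism $A\otimes F_\omega(A)\to A_\omega$. An action $\alpha$ on $A$ induces one on $F_\omega(A)$, also denoted by $\alpha$. We often use the standard reindexing argument: if $D_0\subseteq F_\omega(A)$ is a separable invariant unital subalgebra and $S\subseteq F_\omega(A)$ is separable, then there is an equivariant unital homomorphism $D_0\to F_\omega(A)\cap S'$. We call its image a \emph{copy} of $D_0$. Iterating gives equivariant unital homomorphisms $D_0^{\otimes k}\to F_\omega(A)$.

A positive element $y$ is \emph{wandering} if $y\alpha_g(y)=0$ for all $g\neq1$. If $1=\sum_{j=0}^dy_j$ in $F_\omega(A)$ with all $y_j$ wandering, then lifts of the elements $\alpha_g(y_j)/|G|$ show that $\dimRok(\alpha)\leq d$.

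\begin{prop}\label{prop:necessary}
A partial action with finite Rokhlin dimension on a separable \ca\ is free.
\end{prop}
\begin{proof}
Let $g$ have prime order, and set $B=A_{\langle g\rangle}$ and $\gamma=\alpha_g|_B$. Compressing towers by an invariant approximate identity of $B$, we get finitely many positive elements $y_j\in F_\omega(B)$ with $\sum_jy_j=1$ and $y_j\gamma(y_j)=0$. Let $(y_n)_n$ represent one of them. All limits below are along $\omega$.

Suppose that $\gamma=\Ad(u)$ on $I/J$, and let $a\in I/J$. Then $\gamma(y_n)a=uy_nu^*a\approx y_na$, so $y_n^2a\to0$. Summing over $j$ gives $a=0$, which proves (F1).

Suppose that $\pi$ and $u$ violate (F2), and set $M=\pi(B)''$. The elements $a\in\pi(B)$ whose support has finite trace form a nonzero algebraic ideal, which is dense in $L^2(M)$. For such $a$, the commutators $[\pi(y_n),a]$ tend to zero in norm and have supports of bounded trace. Hence $\|[\pi(y_n),x]\|_2\to0$ for all $x\in L^2(M)$. In $L^2(M)$ we get
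\[\pi(\gamma(y_n))ua=u\pi(y_n)a\approx ua\pi(y_n)\approx\pi(y_n)ua.\]
Thus $\pi(y_n)^2ua\to0$. Summing over $j$ gives $a=0$, a contradiction.
\end{proof}

To pass to global actions, we use Abadie's Morita enveloping action \cite{Aba}. Let $\cK$ be the algebra of $G\times G$ matrices $k$ over $A\rtimes_\alpha G$ with $k_{r,s}\in A_{r^{-1}s}u_{r^{-1}s}$. Define a global action by $\beta_t(k)_{r,s}=k_{t^{-1}r,t^{-1}s}$. Note that $\cK^\beta\cong A\rtimes_\alpha G$.

\begin{prop}\label{prop:global}
Let $\alpha$ be a partial action on a separable \ca\ $A$.
\begin{enumerate}
\item If $\dimnuc(A)<\infty$, then $\dimnuc(\cK)<\infty$.
\item If $\alpha$ is free, then so is $\beta$.
\item If the unit of $F_\omega(\cK)$ is a finite sum of wandering elements, then $\dimRok(\alpha)<\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $p_r\in M(\cK)$ be the diagonal matrix units, and set $I_r=\overline{\cK p_r\cK}$. Identifying $A$ with $p_1\cK p_1$, we have
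\[\beta_t(I_r)=I_{tr},\qquad \cK=\sum_rI_r,\qquad p_1I_rp_1=A_r.\]

(1) Each $I_r$ is Morita equivalent to $A$, and finite nuclear dimension passes to Morita equivalent algebras, quotients and extensions \cite{WZ}.

(2) Let $g$ have prime order, and suppose that $\beta_g$ violates (F1) or (F2). The offending subquotient or representation does not vanish on some $I_t$. After conjugating $g$, we may take $t=1$. An inner automorphism fixes all ideals, and the kernel of an offending representation is invariant and prime. Hence the violation persists on $I=\bigcap_{h\in\langle g\rangle}I_h$.

The implementing unitary commutes with the invariant projection $P=\sum_{h\in\langle g\rangle}p_h$, so the violation persists on the full corner $PIP$. The map $k\mapsto(u_rk_{r,s}u_s^*)_{r,s}$ identifies this corner with $A_{\langle g\rangle}\otimes B(\ell^2\langle g\rangle)$, and $\beta_g$ with $\alpha_g\otimes\Ad(\lambda_g)$. Thus $\alpha_g$ is not free.

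(3) Let $v_t\in F_\omega(\cK)$ be the class of a quasicentral approximate identity of $I_t$, and set $s=\sum_tv_t$. Then $(1-s)_+$ annihilates each $I_t$, so $s\geq1$. Split each of the given wandering elements $y$ into the wandering elements $y^{1/2}s^{-1/2}v_ts^{-1/2}y^{1/2}$, translate these by $t^{-1}$, and divide by $|G|$. We obtain finitely many wandering elements $y_j$, represented by positive contractions $y_{j,n}\in I_1$, with $\sum_{j,g}\beta_g(y_j)=1$.

Set $f^{(j)}_{g,n}=p_1\beta_g(y_{j,n})p_1\in A_g$. For $a\in A$ we have $(f^{(j)}_{g,n}a)_n=\beta_g(y_j)a$ in $\cK_\omega$. This gives conditions (2), (3) and (4) of Definition~\ref{df:Rdim} in the limit. For condition (1), let $e\in A_{g^{-1}}$ be positive, and let $w\in\cK$ have the single entry $\alpha_g(e)u_g$ in position $(1,g)$. Then $w\beta_g(x)w^*=\alpha_g(exe)$ for all $x\in A_{g^{-1}}$. Hence
\[\big(\alpha_g(f^{(j)}_{h,n}exe)\big)_n=w\beta_g\big(\beta_h(y_j)x\big)w^*=\beta_{gh}(y_j)\alpha_g(exe),\]
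and the elements $exe$ are dense in $A_{g^{-1}}$.
\end{proof}

\section{Central sequences and nuclear dimension}

In Sections 3 to 5, $A$ is a separable \ca\ with $\dimnuc(A)\leq m$. We set $D=F_\omega(A)$ and $R=3(m+1)$. In Sections 3 and 4, $\gamma$ is a free automorphism of $A$ of prime order $p$, and $\zeta=e^{2\pi i/p}$.

We use the structure of completely positive contractive (cpc) order zero maps \cite{WZ0}. Such a map has the form $\varphi=h\pi(\cdot)$, where $\pi$ is a homomorphism commuting with the positive element $h$. In particular, its kernel is an ideal, and an order zero positive functional is a multiple of a character.

\subsection{Frames}

\begin{lma}\label{lma:weights}
Let $B$ be separable with $\dimnuc(B)\leq m$, let $F\subseteq B$ be finite, and let $\ep>0$. For $k=0,\ldots,m$ there are finite-dimensional algebras $E_k$, cpc maps $\psi_k\colon B\to E_k$, cpc order zero maps $\varphi_k\colon E_k\to B$, and positive contractions $e_k\in\varphi_k(E_k)$, such that for $b\in F$ we have
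\[\sum_k\varphi_k\psi_k(b)\approx_\ep b\quad\text{and}\quad e_kb\approx_\ep\varphi_k\psi_k(b)\approx_\ep be_k.\]
\end{lma}
\begin{proof}
A sequence of approximations gives cpc maps $\theta_k\colon B\to B_\omega$ whose sum is the inclusion. By Arveson's Radon--Nikodym theorem, $\theta_k(ab)=a\theta_k(b)=\theta_k(a)b$. Take a late term of the sequence and set $e_k=\varphi_k\psi_k(d)$, where $d$ is an approximate unit for $F$.
\end{proof}

\begin{lma}\label{lma:frames}
Let $F\subseteq A$ be finite and let $\ep>0$. For $j=1,\ldots,R$ there are
\begin{itemize}
\item finitely many pairwise orthogonal positive contractions $u_{j,s}\in A$, and positive contractions $v_{j,s}\in A$ with $u_{j,s}v_{j,s}=v_{j,s}$,
\item a homomorphism $\iota_j$ from $B_j=\bigoplus_s\her(u_{j,s})$ to $A$, and a positive contraction $e_j\in A$,
\end{itemize}
with the following properties, where $u_j=\sum_su_{j,s}$, $v_j=\sum_sv_{j,s}$ and $\Gamma_j(y)=\sum_su_{j,s}yu_{j,s}$:
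\begin{itemize}
\item[(a)] $\|[\iota_j(b),e_j]\|\leq\ep\|b\|$ and $\|[\iota_j(b)e_j,a]\|\leq\ep\|b\|$ for $b\in B_j$ and $a\in F$;
\item[(b)] $\sum_j\iota_j(v_j)e_ja\approx_\ep a$ for $a\in F$;
\item[(c)] there are finitely many $c_i\in A$ with $\iota_j\Gamma_j(y)=\sum_ic_i^*yc_i$ for all $y\in\widetilde A$.
\end{itemize}
\end{lma}
\begin{proof}
Let $\eta>0$ be small and apply Lemma~\ref{lma:weights} with tolerance $\eta$. Fix $k$ and write $\varphi_k=h\pi(\cdot)$. Let $(g_i)_{i\geq0}$ be the piecewise linear partition of unity on $[0,\infty)$ with $g_i(i\eta)=1$. Choose continuous $[0,1]$-valued functions $\widetilde g_i$ with $\widetilde g_ig_i=g_i$, supported within $1.4\eta$ of $i\eta$.

The index $j$ consists of $k$ and a residue class modulo $3$. The index $s$ consists of an integer $i\geq2$ in this class and a matrix summand of $E_k$, with matrix units $(\epsilon_{ab})$. Set $e_j=e_k$, and
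\[u_{j,s}=\widetilde g_i(h)\pi(\epsilon_{11}),\qquad v_{j,s}=g_i(h)\pi(\epsilon_{11}),\qquad\iota_j(b)=\sum_a\pi(\epsilon_{a1})b\pi(\epsilon_{1a})\]
for $b\in\her(u_{j,s})$. Then (c) holds with the elements $u_{j,s}\pi(\epsilon_{1a})\in A$.

A contraction in $\iota_j(B_j)$ commutes with $\pi(E_k)$, and with $h$ up to $3\eta$. It therefore commutes with the unit ball of $\varphi_k(E_k)$ up to $3\eta$. Since $e_ka\approx\varphi_k\psi_k(a)\approx ae_k$, this gives (a). Finally, the sum of $\iota_j(v_j)$ over the three residue classes is $\sum_{i\geq2}g_i(h)$, which acts as a unit on $e_k$ up to $2\eta$. This gives (b).
\end{proof}

We call such data a \emph{frame}. Consider a sequence of frames, indexed by $n$, that becomes arbitrarily fine along $\omega$, and let $\mathbf B_j$ be the ultraproduct of the algebras $B_j$. By (a) and (b), the formula $Q_j(b)=\iota_j(b)e_j$ defines cpc order zero maps $Q_j\colon\mathbf B_j\to D$ with $\sum_jQ_j(v_j)=1$.

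A bounded central sequence $x=(x_n)_n$ is \emph{adapted} to the frames if $\|\iota_j\Gamma_j(x_n)-x_n\iota_j(u_j^2)\|\to0$ for all $j$. By (c), this holds whenever $x_n$ commutes well enough with a finite set determined by the $n$-th frame. If $x$ is adapted, then
\begin{equation}\label{eq:adapted}
xQ_j(u_j^2b)=Q_j(\Gamma_j(x)b)\quad\text{for all }b\in\widetilde{\mathbf B}_j.
\end{equation}

\subsection{Approximately central eigenvectors}
This is where freeness enters the proof.

\begin{lma}\label{lma:vN}
Let $\rho$ be a $\gamma$-invariant state on $A$, with GNS representation $\pi$. There are contractions $y_n\in A$ with $\gamma(y_n)=\zeta y_n$, such that $\pi([y_n,a])\to0$ for all $a\in A$ and $\pi(y_n^*y_n)\to1$, both strongly.
\end{lma}
\begin{proof}
Set $M=\pi(A)''$ and let $\xi$ be the cyclic vector. Since $[y,a]b=[y,ab]-a[y,b]$, it suffices to find, for finite $S\subseteq A$ and $\eta>0$, a contraction $y$ with
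\begin{equation}\label{eq:vN}
\gamma(y)=\zeta y,\qquad\|y\xi\|>1-\eta,\qquad\|[y,a]\xi\|<\eta\ \text{ for }a\in S.
\end{equation}
By Kaplansky's density theorem and averaging, it is enough to find $y$ in $M$.

Let $z$ be the largest central projection such that $\gamma$ is trivial on the center of $Mz$. The center of $M(1-z)$ contains a projection whose translates partition $1-z$, and hence a unitary $y$ with $\gamma(y)=\zeta y$. On $Mz$, the central decomposition writes $\rho$ as an integral of factor states, almost all of which are invariant. Solutions for these states can be chosen in a fixed countable subset of $A$, and then glued by central projections. We may thus assume that $M$ is a factor and, by Remark~\ref{rem:perm}, that $\pi$ is faithful.

\textbf{Case 1:} \emph{$\pi$ is traceable.} By (F2), $\gamma$ is outer on $M$. Thus $M$ is injective of type II, and $M^\gamma$ is a factor of the same type. Using matrix units in $M^\gamma$, write $(M,\gamma)=(M_0\bar\otimes B(\mathcal H),\gamma_0\otimes\mathrm{id})$ with $M_0$ of type II$_1$. By Connes' theorems \cite{Con76,Con77}, $M_0$ is hyperfinite and $\gamma_0$ is conjugate to $\bigotimes_{\N}\Ad(\mathrm{diag}(1,\zeta,\ldots,\zeta^{p-1}))$. The cyclic shift in a late tensor factor satisfies \eqref{eq:vN}.

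\textbf{Case 2:} \emph{$\pi$ is not traceable.} We use excision, in the manner of \cite{KR}. Being prime and separable, $A$ has a faithful irreducible representation $\sigma$. Its image contains no nonzero compact operator, since $\gamma$ would be inner on an elementary ideal. Let $\phi$ be a vector state of $\sigma$.

By nuclearity, $\mathrm{id}_A$ approximately factors through matrix algebras by cpc maps. By Voiculescu's theorem \cite[Section~1.7]{BO}, the map into the matrices may be taken to be a compression of $\sigma$. Using Kadison's transitivity theorem, we get finitely many $d_i,c_{ki}\in A$ such that
\[\Phi(a)=\sum_{i,j,k}\phi(d_i^*ad_j)c_{ki}^*c_{kj}\]
is cpc on $\widetilde A$ and close to the identity on a prescribed finite subset of $A$.

By (F1), no nontrivial power of $\gamma$ is inner on a nonzero invariant ideal. For finite groups this implies Kishimoto's condition \cite{KM} (see also \cite[Lemma~7.1]{OP}): every nonzero hereditary subalgebra contains a positive $h$ of norm one with $hs\gamma^j(h)\approx0$, for $0<j<p$ and all $s$ in a prescribed finite set. Apply this to a hereditary subalgebra on which an element excising $\phi$ \cite{AAP} acts almost as a unit. Then also $hsh\approx\phi(s)h^2$.

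Since $\pi$ is not traceable, the spectral projection of $h$ for a small neighborhood of $1$ is infinite in $M$. So it dominates the pairwise orthogonal ranges of isometries $T_k\in M$. Then $v=\sum_{i,k}d_iT_kc_{ki}$ satisfies
\[v^*av\approx\Phi(a)\quad\text{and}\quad v^*a\gamma^j(v)\approx0\]
for $0<j<p$ and all $a$ in a prescribed finite subset of $\widetilde A$. Set $y=p^{-1/2}\sum_{j=0}^{p-1}\zeta^{-j}\gamma^j(v)$. Then $\gamma(y)=\zeta y$, the norm of $y$ is at most about $1$, and $y^*ay\approx a$ on a prescribed finite subset of $A$. Rescaling $y$ and expanding $\|[y,a]\xi\|^2$ gives \eqref{eq:vN}.
\end{proof}

We upgrade to centrality in norm by averaging, as in \cite{Haa}. The price is that the number $L$ below is uncontrolled.

\begin{prop}\label{prop:candidates}
Let $F\subseteq A$ be finite, let $d\in A$ be a positive contraction, and let $\ep>0$. There are $x_1,\ldots,x_L\in A$ of norm at most $R$ with
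\[\gamma(x_l)=\zeta x_l,\qquad\|[x_l,a]\|<\ep\ \text{ for }a\in F,\qquad\frac1L\sum_ldx_l^*x_ld\geq d^2-\ep.\]
\end{prop}
\begin{proof}
By the Hahn--Banach theorem, it suffices to find, for each state $\rho_0$, one element $x$ of norm at most $R$ with the first two properties and $\rho_0(dx^*xd)\geq\rho_0(d^2)-\ep/2$. Take a fine frame for the translates of $F\cup\{d\}$, and set
\[\Theta(y)=\sum_je_j^{1/2}\iota_j\big(v_j^{1/2}\Gamma_j(y)v_j^{1/2}\big)e_j^{1/2},\qquad\overline\Theta=\frac1p\sum_k\gamma^k\circ\Theta\circ\gamma^{-k}.\]
The map $\overline\Theta$ is equivariant, has norm at most $R$, and is of the form $y\mapsto\sum_ic_i^*yc_i$ with $c_i\in A$. Moreover $\overline\Theta(1)d\approx d$, and $\overline\Theta$ sends all contractions to elements that almost commute with $F$.

Apply Lemma~\ref{lma:vN} to $\rho=\frac1p\sum_k\rho_0\circ\gamma^k$, and set $x_n=\overline\Theta(y_n)$. Then $\pi(x_n-y_n\overline\Theta(1))\to0$ strongly. Since $\rho_0$ is a vector state of $\pi$, we get $\rho_0(dx_n^*x_nd)\to\rho_0(d\overline\Theta(1)^2d)\approx\rho_0(d^2)$.
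\end{proof}

\subsection{Characters}
A \emph{central family} is a uniformly bounded sequence of finite selfadjoint sets $S_n\subseteq A$ with $\lim_\omega\max_{x\in S_n}\|[x,a]\|=0$ for all $a\in A$. We regard elements of $\prod S_n$ as elements of $D$. For a finite family $(d_t)$, averaging over signs gives
\begin{equation}\label{eq:column}
\Big\|\sum_t|[d_t,a]|^2\Big\|\leq\max_{\pm}\Big\|\Big[\sum_t\pm d_t,a\Big]\Big\|^2.
\end{equation}
Thus, if all the signed sums almost commute with $a$, then so does the column with entries $d_t$.

\begin{lma}\label{lma:char}
Let $\chi$ be a character of $D$, and let $(S_n)$ be a central family. There are finite sets $T_n$, contractive positive functionals $\lambda_t$ on $A$, and pairwise orthogonal positive contractions $d_t\in A$, for $t\in T_n$, with the following properties. The formula $\Lambda(f)=(\sum_tf_n(t)d_t)_n$ defines an order zero map $\prod_\omega\ell^\infty(T_n)\to D$ with $\chi(\Lambda(1))>0$, and
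\[x\Lambda(f)=\Lambda(f)x=\Lambda(f\widehat x)\]
for all $x\in\prod S_n$, where $\widehat x_n(t)=\lambda_t(x_n)$.
\end{lma}
\begin{proof}
Choose frames that become fine so slowly that every element of $\prod S_n$ is adapted. Fix $j$ with $\chi(Q_j(v_j))>0$, and drop it from the notation. Then $\chi\circ Q$ is a positive multiple of a character $\chi'$ of $\mathbf B$, and $\chi'(u)=1$.

The $n$-th algebra $B$ has nuclear dimension at most $m$ \cite{WZ}. Apply Lemma~\ref{lma:weights} to it, for the set $\Gamma(S_n)\cup\{u^2\}$ and tolerance $1/n$. For one of the $m+1$ indices, the resulting data $(E_n,\psi,\varphi,e')$ satisfy $\chi'(\varphi\psi(u^2))>0$. The functional $\chi'\circ\varphi$ is a multiple of a character of $\prod_\omega E_n$. It vanishes on the summands of size at least two, because their unit is a sum of three projections, each equivalent to a projection orthogonal to it.

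Let $T_n$ be the set of one-dimensional summands $t$ of $E_n$ with $\psi_t(u^2)>0$. Set
\[\lambda_t(x)=\frac{\psi_t(\Gamma(x))}{\psi_t(u^2)},\qquad\kappa(f)=\varphi(1)\varphi(f\psi(u^2)),\qquad\Lambda=Q\circ\kappa.\]
Then $\chi(\Lambda(1))>0$. In $\mathbf B$ we have $\kappa(f)=u^2e'\varphi(f)$. So for $x\in\prod S_n$, equation \eqref{eq:adapted} gives
\[x\Lambda(f)=Q\big(\Gamma(x)e'\varphi(f)\big)=Q\big(\varphi(\psi\Gamma(x))\varphi(f)\big)=\Lambda(f\widehat x).\]
The other identity follows by taking adjoints. Finally, the elements $k_t=\iota(\kappa(\delta_t))$ are pairwise orthogonal. By \eqref{eq:column} and part (a) of Lemma~\ref{lma:frames}, the elements $d_t=k_t^{1/2}ek_t^{1/2}$ represent $\Lambda$.
\end{proof}

\begin{cor}\label{cor:abelian}
Let $\chi$ be a character of $D$, and let $D_1\subseteq D$ be a separable subalgebra. There is a positive $e\in D\cap D_1'$ with $\chi(e)>0$ and $e\,\Comm(D_1)=0$.
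\end{cor}
\begin{proof}
Choose a central family such that $\prod S_n$ contains a dense subset of the unit ball of $D_1$, and take $e=\Lambda(1)$.
\end{proof}

\begin{prop}\label{prop:nofixed}
No character of $D$ is $\gamma$-invariant.
\end{prop}
\begin{proof}
Suppose that $\chi\circ\gamma=\chi$. Apply Proposition~\ref{prop:candidates} with increasing precision, letting $d$ run through an approximate identity. Let $S_n$ consist of the resulting elements $x_l$ and their adjoints. Then $y=(\frac1L\sum_lx_l^*x_l)_n$ satisfies $y\geq1$ in $D$.

Apply Lemma~\ref{lma:char} to $(S_n)$. Its identities hold for all sequences, hence uniformly, so they may be averaged over $l$. Let $f$ be the indicator function of the set of $t$ with $|\lambda_t(x_l)|<1/2$ for all $l$. Then $\Lambda(f)\leq y\Lambda(f)\leq\Lambda(f)/4$, so $\Lambda(f)=0$.

Partition the rest of $T_n$ into sets, numbered $i=1,\ldots,r_n$, such that on each set some function $t\mapsto\lambda_t(x_l)$ is within $1/n$ of a constant of modulus at least $1/2$. Let $z_i$ be the sum of the $d_t$ over the $i$-th set. For any sequence of indices $(i_n)$, the element $z=(z_{i_n})_n$ satisfies $zx=xz=\mu z$, for some $\mu\neq0$ and some $x$ with $\gamma(x)=\zeta x$. Hence $\mu z\gamma(z)=zx\gamma(z)=\zeta^{-1}\mu z\gamma(z)$, and so
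\begin{equation}\label{eq:zorth}
z\gamma(z)=0.
\end{equation}
Set $Z_J=\sum_{i\in J}z_i$ for $J\subseteq\{1,\ldots,r_n\}$, let $Z$ be the full sum, and set
\[w=\sum_iz_i\gamma(Z_{>i})z_i.\]
Then $\theta=\chi(Z)$ is positive. The elements $Z_J$ form a central family, so $w$ is a central sequence of contractions by \eqref{eq:column}.

Apply Lemma~\ref{lma:char} again, now to the family $(S_n')$ of all $\gamma^k(Z_J)$ and $\gamma^k(w)$. Denote the result by $\Lambda'$, $\lambda_t'$ and $d_t'$. Fix $0<\eta<\theta$. Let $U_n$ be the set of $t$ with
\[|\lambda_t'(\gamma^kZ)-\theta|<\eta\quad\text{and}\quad|\lambda_t'(\gamma^kw)-\chi(w)|<\eta\quad\text{for all }k.\]
The functional $\chi\circ\Lambda'$ is a multiple of a character sending $\widehat x$ to $\chi(x)$, so $\Lambda'(1_U)\neq0$. By \eqref{eq:column} and orthogonality, $\|\Lambda'(1_U)a\|=\lim_\omega\max_{t\in U_n}\|ad_t'\|$ for $a\in A$. Hence there are $t_n\in U_n$ such that $d=(d'_{t_n})_n$ is nonzero in $D$. With $\lambda(x)=\lim_\omega\lambda'_{t_n}(x_n)$, we have $xd=\lambda(x)d$ for all $x\in\prod S_n'$.

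Fix $k\in\mathbb Z_p$. Since $Z_JZ_{J^c}=0$, we have $\lambda(\gamma^kZ_J)\lambda(\gamma^kZ_{J^c})=0$ for every sequence of sets $J$. The measures $J\mapsto\lambda'_{t_n}(\gamma^kZ_J)$ therefore concentrate at one point in the limit. That is, there is a sequence of indices $i_k$ with $\gamma^k(Z-z_{i_k})d=0$. The other summands of $w$ add up to at most $(Z-z_{i_k})^2$, so
\[\lambda(\gamma^kw)=\lambda(\gamma^kZ)^2\,\lambda(\gamma^{k+1}Z_{>i_k}).\]
This is at least $(\theta-\eta)^3$ if $i_{k+1}>i_k$ along $\omega$, and it is zero otherwise. By \eqref{eq:zorth}, $i_{k+1}\neq i_k$ along $\omega$. Going around the cycle $\mathbb Z_p$, we see that both cases occur. Thus $(\theta-\eta)^3-\eta\leq\chi(w)\leq\eta$, which is false for small $\eta$.
\end{proof}

\section{Fullness in the central sequence algebra}

In this section we show that $\gamma$ is nontrivial on every nonzero invariant quotient of $D$. We use two standard facts about a unital \ca\ $C$. First, the extreme tracial states of $C^{\otimes k}$ are products of tracial states. Second, if $\pi$ is an irreducible representation of $C^{\otimes k}$, with restrictions $\pi_i$ to the factors, then
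\begin{equation}\label{eq:product}
\ker(\pi)\subseteq\ker(\pi_1\otimes\cdots\otimes\pi_k).
\end{equation}
This holds because commuting factors generate their algebraic tensor product, on which the spatial norm is minimal. For $x\in C$, we write $x_i$ for its copy in the $i$-th factor.

\subsection{Tensor powers}

\begin{lma}\label{lma:generic}
Let $C$ be a unital \ca, and let $q\in\Comm(C)$ be a positive contraction. There are $k\in\N$ and a positive contraction $H\in C^{\otimes k}$ such that $((2q-1)_+)^{\otimes k}$ vanishes in every representation in which $H$ is a scalar.
\end{lma}
\begin{proof}
Choose selfadjoint $h_1,\ldots,h_N\in C$, with $N\geq2$, such that $q$ is within $1/2$ of the ideal generated by their commutators. If $\pi((2q-1)_+)\neq0$, then the $\pi(h_a)$ do not all commute, so they span at least two dimensions modulo the scalars. Hence there are two hermitian functionals on $\pi(C)$, vanishing at $1$, whose values on the $h_a$ form a real $2\times N$ matrix of rank two.

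Choose $k$ with $2^k>2Nk$. Consider the tuples $(T_1,\ldots,T_k,c)$, where each $T_i$ is a real $2\times N$ matrix of rank two and $c\in(\R^N)^{\otimes k}$ satisfies $(T_1\otimes\cdots\otimes T_k)c=0$. They form a manifold of dimension $2Nk+N^k-2^k<N^k$. By Sard's theorem, some $c$ occurs in no such tuple. Set
\[H=\sum c_{a_1,\ldots,a_k}h_{a_1}\otimes\cdots\otimes h_{a_k}.\]
If the conclusion fails for $H$, it fails in an irreducible representation. By \eqref{eq:product}, $H$ is then scalar in some $\pi_1\otimes\cdots\otimes\pi_k$ with $\pi_i((2q-1)_+)\neq0$ for all $i$. Applying the functionals above contradicts the choice of $c$. An affine change makes $H$ a positive contraction.
\end{proof}

\begin{lma}\label{lma:windows}
Let $\delta>0$ and $L\in\N$. There are $k\in\N$ and continuous functions $f_l,f_l'\colon\R\to[0,1]$, for $l=1,\ldots,L$, such that the $f_l$ are pairwise orthogonal, $f_lf_l'=f_l'$, and
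\[\int f_l'\,d(\mu_1*\cdots*\mu_k)\geq\frac1{2L}\]
for all probability measures $\mu_i$ on $[0,1]$ of variance at least $\delta$.
\end{lma}
\begin{proof}
Choose such functions on the circle, with the $f_l'$ of Haar integral at least $2/(3L)$. There is $n$ such that their integrals are at least $1/(2L)$ for every probability measure whose Fourier coefficients of orders $1,\ldots,n$ have modulus at most $1/n$. Compose the functions with $x\mapsto e^{ix/n}$. For $|s|\leq1$ we have
\[|\widehat\mu_i(s)|^2=\iint\cos(s(x-x'))\,d\mu_i(x)\,d\mu_i(x')\leq1-s^2\delta/2,\]
so any large $k$ works.
\end{proof}

The point of the next result is that $N$ and $c$ do not depend on $L$.

\begin{prop}\label{prop:dichotomy}
There are $N\in\N$ and $c>0$ with the following property. For every $L\in\N$ there are unitaries $W_1,\ldots,W_N\in D$ and invariant positive contractions $p_l,p_l'\in D$, for $l=1,\ldots,L$, such that the $p_l$ are pairwise orthogonal, $p_lp_l'=p_l'$, and $z=\sum_j|W_j-\gamma(W_j)|^2$ satisfies
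\begin{equation}\label{eq:dichotomy}
\sigma\big((z-c)_++Lp_l'\big)\geq c\,\sigma(1)
\end{equation}
for all $l$ and all traces $\sigma\colon D_+\to[0,\infty]$.
\end{prop}
\begin{proof}
Let $J$ be the ideal generated by all $x-\gamma(x)$. The map $D^\gamma\to D/J$ is onto, and $D/J$ has no characters by Proposition~\ref{prop:nofixed}. So there is a positive contraction $q\in\Comm(D^\gamma)$ with $1-q\in J$. Choose a separable invariant unital $D_0\subseteq D$ with $q\in\Comm(D_0^\gamma)$, containing finitely many selfadjoint elements $x$ of norm at most $1/2$ such that $1-q$ is within $1/4$ of the ideal of $D_0$ generated by the corresponding $x-\gamma(x)$.

Apply Lemma~\ref{lma:generic} to $D_0^\gamma$. We obtain a tensor power $C$ of $D_0$ and an invariant positive contraction $H\in C$. Let $X\subseteq C$ be the finite set of copies of the chosen elements $x$ in all factors. In a nonzero representation of $C$ where $x=\gamma(x)$ for all $x\in X$, each copy of $q$ is at least $3/4$, so $H$ is not a scalar.

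We treat tracial states and nonzero representations of $C$ in parallel, letting $\|\cdot\|$ denote the corresponding $2$-norm or operator norm. Taking limits of tracial states and ultraproducts of representations, we find $\delta\in(0,1)$ such that each of them satisfies one of the following:
\begin{itemize}
\item[(i)] $H$ has variance at least $\delta$ in the tracial state, respectively in some vector state of the representation;
\item[(ii)] $\|x-\gamma(x)\|\geq\delta$ for some $x\in X$.
\end{itemize}
Set $N=3|X|$ and $c=\delta^3/36$.

Given $L$, take $k$, $f_l$ and $f_l'$ from Lemma~\ref{lma:windows}. In $C^{\otimes k}$, set $p_l=f_l(\sum_iH_i)$ and $p_l'=f_l'(\sum_iH_i)$. Let the $W_j$ be the unitaries
\[\exp(\mathrm ix_1),\qquad\prod_{i\text{ even}}\exp(\mathrm iH_{i-1}x_i),\qquad\prod_{i\geq3\text{ odd}}\exp(\mathrm iH_{i-1}x_i),\]
for $x\in X$. In each product, different terms lie in disjoint pairs of tensor factors.

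\textbf{Claim:} \emph{consider a product of $k$ tracial states or of $k$ representations. If some factor fails (i), then $\|W_j-\gamma(W_j)\|^2\geq2c$ for some $j$.}

For selfadjoint $a,b$ of operator norm at most $1/2$, the exponential series gives
\[\|e^{\mathrm ia}-e^{\mathrm ib}\|\geq(2-e^{1/2})\|a-b\|\geq\tfrac13\|a-b\|\]
in either norm. Let $i$ be the first factor failing (i), and let $x$ witness (ii) there. If $i=1$, then $\exp(\mathrm ix_1)$ works. Otherwise, let $W$ be the product containing $\exp(\mathrm iH_{i-1}x_i)$. Then $W^*\gamma(W)=w\otimes w'$, where $w'$ is a unitary in the other factors, and $w$ is obtained by substituting $H_{i-1}$ for $s$ in
\[w(s)=e^{-\mathrm isx}e^{\mathrm is\gamma(x)}.\]
For $s,s'\in[0,1]$ we have
\[\|w(s)-w(s')\|=\|e^{\mathrm i(s'-s)x}-e^{\mathrm i(s'-s)\gamma(x)}\|\geq\delta|s-s'|/3.\]
The factor $i-1$ satisfies (i); let $\mu$ be the corresponding distribution of $H$. For every scalar $\lambda$,
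\[\|w-\lambda\|^2\geq\int\|w(s)-\lambda\|^2\,d\mu\geq\frac14\iint\|w(s)-w(s')\|^2\,d\mu\,d\mu\geq\frac{\delta^3}{18}.\]
By the spectral theorem for $w'$, we get $\|w\otimes w'-1\|^2\geq\delta^3/18=2c$. This proves the claim.

If instead all factors satisfy (i), then the corresponding product state is at least $1/(2L)$ on $p_l'$. Hence $(z-c)_++Lp_l'$ is nonzero in every product representation, and has trace at least $c$ in every product of tracial states. It is therefore full, by \eqref{eq:product}, and has trace at least $c$ in every tracial state. Both properties persist under an equivariant unital homomorphism $C^{\otimes k}\to D$. A trace on $D$ that is finite on a full element is bounded, so \eqref{eq:dichotomy} follows.
\end{proof}

\subsection{From traces to fullness}
We write $[a]$ for the Cuntz class of $a$, and $d_\tau(a)=\sup_n\tau(a^{1/n})$. We need the following consequence of finite nuclear dimension. If $a,b\in A_+$ and $K\in\N$ satisfy $d_\tau(a)\leq Kd_\tau(b)$ for all lower semicontinuous traces $\tau$, then
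\begin{equation}\label{eq:comparison}
[a]\leq2K(m+1)[b].
\end{equation}
Indeed, since $A$ is exact, the $d_\tau$ are all the functionals on its Cuntz semigroup \cite{ERS}. By \cite[Proposition~2.2.6]{Rob13}, for each $\eta>0$ there is $k$ with $(k+1)[(a-\eta)_+]\leq k\cdot2K[b]$. Robert's $m$-comparison theorem \cite{Rob11} then gives $[(a-\eta)_+]\leq(m+1)\cdot2K[b]$.

\begin{thm}\label{thm:full}
The elements $x-\gamma(x)$, for $x\in D$, generate $D$ as an ideal.
\end{thm}
\begin{proof}
Take $N$ and $c$ from Proposition~\ref{prop:dichotomy}, and set $\kappa=|1-\zeta|^2$. Decreasing $c$, we may assume that $c\leq\kappa/4$.

\textbf{Claim:} \emph{there is $K\in\N$ with the following property. Let $F\subseteq A$ be finite, let $\ep\in(0,1)$, and let $(u_s,v_s)$ be finitely many pairs of positive contractions with $u_sv_s=v_s$. Then there are $w_0,\ldots,w_N\in A$ of norm at most $R$, commuting with $F$ up to $\ep$, and $r_{s,1},\ldots,r_{s,K}\in\her(u_s)$ of norm at most $K$, such that $y=\sum_j|w_j-\gamma(w_j)|^2$ satisfies}
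\[\sum_ir_{s,i}^*u_syu_sr_{s,i}\approx_\ep v_s\quad\text{\emph{for all }}s.\]

Use Proposition~\ref{prop:candidates} to find eigenvectors $x_1,\ldots,x_L$, commuting with $F$ up to $\ep/2$, such that $\frac1L\sum_lu_sx_l^*x_lu_s\geq u_s^2-1/4$ for all $s$. Apply Proposition~\ref{prop:dichotomy} to this $L$, and set
\[W_0=\sum_lx_lp_l\in A_\omega.\]
Since the $p_l$ are orthogonal, invariant and central, $W_0$ has norm at most $R$, commutes with $F$ up to $\ep/2$, and satisfies $\gamma(W_0)=\zeta W_0$. The $w_j$ will be late terms of sequences representing $W_0,\ldots,W_N$.

Fix $s$ and drop it from the notation. Set $a_l=ux_l^*x_lu$, and
\[b=\sum_{j=0}^Nu|W_j-\gamma(W_j)|^2u=u^2z+\kappa\sum_la_lp_l^2\in A_\omega.\]
Let $v'\in A$ be any positive contraction with $uv'=v'$. Let $\tau$ be a lower semicontinuous trace on $A_\omega$, and set $\beta=d_\tau((b-c)_+)$. Recall that $b'\leq b$ implies $[(b'-c)_+]\leq[(b-c)_+]$. Hence both $v'(z-c)_+$ and $\sum_l(a_l-1/4)_+p_l'$ are Cuntz below $(b-c)_+$. Setting $m_l=v'^{1/2}(a_l-1/4)_+v'^{1/2}\leq R^2v'$, we get
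\[\tau(m_l(z-c)_+)\leq4NR^2\beta\quad\text{and}\quad\sum_l\tau(m_lp_l')\leq R^2\beta.\]
Moreover $\frac1L\sum_lm_l\geq v'/2$. Apply \eqref{eq:dichotomy} to the trace $\tau(m_l\,\cdot\,)$ on $D$ and average over $l$. This gives
\begin{equation}\label{eq:tracebound}
\tau(v')\leq K_0\,d_\tau((b-c)_+),\quad\text{where }K_0=2(4N+1)R^2/c.
\end{equation}

Fix an integer $K_1>2K_0$, and let $(b_n)_n$ be the sequence representing $b$. For $\omega$-almost all $n$, we assert that
\begin{equation}\label{eq:finitelevel}
d_\tau((v-\ep/2)_+)\leq K_1d_\tau((b_n-c/2)_+)
\end{equation}
for all lower semicontinuous traces $\tau$ on $A$. Otherwise there are such traces $\tau_n$ for which, after scaling, the left side is at least $1$ and the right side is at most $1$. The formula $\tau(x)=\sup_{\eta>0}\lim_\omega\tau_n((x_n-\eta)_+)$ defines a lower semicontinuous trace on $A_\omega$ \cite[Lemma~3.1]{ERS}. It satisfies $d_\tau((b-c)_+)\leq1/K_1$. Take $v'=f(v)$, where $0\leq f\leq1$, $f(0)=0$ and $f=1$ on $[\ep/2,1]$. Then $\tau(v')\geq1/2$, contradicting \eqref{eq:tracebound}.

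Choose $n$ such that \eqref{eq:finitelevel} holds for all $s$ and the $n$-th terms of the $W_j$ commute with $F$ up to $\ep$. By \eqref{eq:comparison}, there are $2K_1(m+1)$ elements $r_i'\in\her(u)$ with $\sum_ir_i'^*(b_n-c/2)_+r_i'\approx_\ep v$. Set $r_i=g(b_n)r_i'$, where $g(t)=((t-c/2)_+/t)^{1/2}$. Then $\sum_ir_i^*b_nr_i\approx_\ep v$ and $\sum_ir_i^*r_i\leq4/c$. This proves the claim.

Now take a sequence of increasingly fine frames, and apply the claim to all the pairs of the $n$-th frame. We choose $F$ and $\ep$ so that the resulting sequences $w_0,\ldots,w_N$ are central and $y$ is adapted. Then $y$ lies in the ideal $J$ generated by all $x-\gamma(x)$. By \eqref{eq:adapted}, so does $Q_j(\Gamma_j(y))=yQ_j(u_j^2)$. Summing the $r_{s,i}$ over $s$, we see that $v_j=\sum_{i=1}^Kr_i^*\Gamma_j(y)r_i$ in $\mathbf B_j$. Since $Q_j$ has order zero, $Q_j^{-1}(J)$ is an ideal, so it contains $v_j$. Thus $1=\sum_jQ_j(v_j)\in J$.
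\end{proof}

\section{Construction of the towers}

In this section, $\alpha$ is a free global action of $G$ on $A$. For $y\in D$, we set $\overline y=\sum_g\alpha_g(y)\in D^G$. Let $\cP$ be the set of finite sums of wandering elements of $D$, and let $\cL$ be its linear span. Our goal is to show that $1\in\cP$.

If $y$ is wandering, then so is every positive element of $\her(y)$, and thus $\her(y)\subseteq\cL$. In particular, if $d$ commutes with $y$, then $dy\in\cL$, and $dy\in\cP$ when $d\geq0$.

\begin{lma}\label{lma:saturated}
There are $\xi_1,\ldots,\xi_N\in D$ with $\sum_i\xi_i^*\alpha_g(\xi_i)=\delta_{g,1}$ for all $g\in G$.
\end{lma}
\begin{proof}
Fix $g\neq1$, of order $n$. Some power of $g$ has prime order, so by Theorem~\ref{thm:full} the elements $x-\alpha_g(x)$ generate $D$. Hence $1$ is a finite sum of products $azb$ of eigenvectors of $\alpha_g$, where $z$ has eigenvalue different from $1$. One of $b$ and $zb$ has eigenvalue different from $1$, so such eigenvectors generate $D$ as a left ideal. After normalizing, we get $\sum_iz_i^*z_i=1$ with $\alpha_g(z_i)=\lambda_iz_i$ and $\lambda_i\neq1$.

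Take $n^2$ commuting copies of this family. For each choice $\mathbf i$ of one $z_i$ from every copy, some eigenvalue $\lambda$ occurs at least $n$ times. For $0\leq k<n$, form the product of the chosen elements, keeping $k$ of the factors with eigenvalue $\lambda$ and replacing all other factors by their absolute values. Call it $z_{\mathbf i,k}$. It has eigenvalue $\lambda^k$, and $|z_{\mathbf i,k}|$ does not depend on $k$. Since $\sum_k\lambda^k=0$, the elements $\xi=n^{-1/2}z_{\mathbf i,k}$ satisfy $\sum\xi^*\xi=1$ and $\sum\xi^*\alpha_g(\xi)=0$.

Finally, place these families, for $g\neq1$, in commuting copies and take all products.
\end{proof}

\begin{lma}\label{lma:invertible}
The set $\cP$ contains an invertible element.
\end{lma}
\begin{proof}
Let $\chi$ be a character of $D$. By Proposition~\ref{prop:nofixed}, the characters $\chi\circ\alpha_g$ are distinct. Choose $h\geq0$ with $\chi(\alpha_g(h))=\delta_{g,1}$. Set $h'=(h-\sum_{g\neq1}\alpha_g(h))_+$, and let $D_1$ be generated by the translates of $h$. Then $h'\alpha_g(h')\in\Comm(D_1)$ for $g\neq1$. With $e$ as in Corollary~\ref{cor:abelian}, the element $eh'$ is wandering and $\chi(eh')>0$.

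By compactness, there are a separable invariant unital $D_0\subseteq D$ and a finite sum $s_0=\sum_i\overline{y_i}$, with $y_i\in D_0$ wandering, such that $(1-s_0)_+\in\Comm(D_0)$. If $\pi$ is a finite-dimensional representation of $D$, then a suitable copy of $D_0$ is mapped into the center of $\pi(D)$. The corresponding copy of $s_0$ is invertible under $\pi$.

Let $I$ be the closed left ideal of $D^G$ generated by all $\overline y$ with $y$ wandering. It is invariant under unitary conjugation, and hence two-sided. It suffices to show that $I=D^G$. Otherwise, let $\sigma$ be an irreducible representation of $D^G$ vanishing on $I$, and let $\xi_1,\ldots,\xi_N$ be as in Lemma~\ref{lma:saturated}.

Suppose that $\sigma$ is finite-dimensional. Extend a vector state of $\sigma$ to an invariant state on $D$. Its GNS representation is finite-dimensional, because $x=\sum_i\xi_i^*\,\overline{\xi_ix}$ for all $x\in D$. But this state vanishes on every copy of $s_0$, a contradiction.

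Suppose that $\sigma$ is infinite-dimensional. By Kadison's transitivity theorem and projectivity of the cone over $M_N$, there is a cpc order zero map $\theta\colon M_N\to D^G$ with $\sigma(\theta(\epsilon_{11}))\neq0$. Passing to a copy, we may assume that the $\xi_i$ and their translates commute with its image. Then $x=\sum_i\xi_i\theta(\epsilon_{i1})$ satisfies $x^*\alpha_g(x)=\delta_{g,1}\theta(\epsilon_{11})^2$. Thus $y=xx^*$ is wandering, and
\[\overline x\,\overline x^*\leq|G|\,\overline y\quad\text{and}\quad\overline x^*\,\overline x=|G|\,\theta(\epsilon_{11})^2.\]
Hence $\theta(\epsilon_{11})\in I$, a contradiction.
\end{proof}

Fix a finite family $(y_i)$ of wandering elements, permuted by $G$, such that $s=\sum_iy_i$ is an invertible contraction. For commuting copies $s_1,\ldots,s_n$ of $s$, the element
\begin{equation}\label{eq:geometric}
t=1-\prod_j(1-s_j)=\sum_js_j\prod_{i<j}(1-s_i)
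\end{equation}
belongs to $\cP$, and $\|1-t\|\leq\|1-s\|^n$. This approximates the unit, but with an unbounded number of summands. To merge them, we move the errors into orthogonal hereditary subalgebras. The next computation is of a kind familiar from the theory of Lie ideals \cite{Rob16}.

\begin{lma}\label{lma:move}
Let $e\in D^G$ be positive and let $\eta>0$. The algebraic ideal of $D^G$ generated by $(e-\eta)_+$ is contained in $\cL+\her(e)$.
\end{lma}
\begin{proof}
First let $v\in D^G$ satisfy $v^2=0$, and take a copy of $(y_i)$ commuting with $v$. Then $v=\sum_{i,j}vy_is^{-2}y_j$. The $(i,j)$-th term lies in the hereditary subalgebra of the wandering element $vv^*y_i+v^*vy_j$. Thus $\cL$ contains all square-zero elements of $D^G$.

Now set $a=(e-\eta)_+^{1/2}$, and choose positive $f,f'\in C^*(e)$ with $fa=a$ and $f'f=f$. Let $x=x_1a^2x_2$ with $x_1,x_2\in D^G$. The elements $w=(1-f)x_1a$ and $u=ax_2(1-f)$ have square zero, and
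\[x=wu+fxf+fx(1-f)+(1-f)xf.\]
We have $uw\in\her(e)$, while $[w,u]=(1+w)u(1-w)-u+wuw$ is a sum of square-zero elements. Next, $fx(1-f)=fx(f'-f)+fx(1-f')$ is the sum of an element of $\her(e)$ and a square-zero element. The last term is similar.
\end{proof}

\begin{lma}\label{lma:twins}
There are orthogonal positive $e,e'\in D^G$, and elements $b\in\her(e)$ and $b'\in\her(e')$ of norm less than $1$, such that $1-b$ and $1-b'$ belong to $\cL$.
\end{lma}
\begin{proof}
Set $b_0=1-\sum_iy_i^{1/2}s^{-1}y_i^{1/2}\in D^G$. Then $1-b_0\in\cL$, and $b_0$ lies in the commutator ideal of the algebra generated by the $y_i$. By Corollary~\ref{cor:abelian}, compactness and averaging, there is a positive $d\in D^G$ with $db_0=0$ and $\chi(d)\geq1$ for all characters $\chi$ of $D$. So $q=(1-d)_+$ satisfies $q\in\Comm(D)$ and $qb_0=b_0$.

We check that $q\in\Comm(D^G)$. Choose a separable invariant $D_1\subseteq D$ with $q\in\Comm(D_1)$, and a copy $(y_i')$ of $(y_i)$ commuting with $D_1$, with sum $s'$. Let $\chi$ be a character of $D^G$. The functional $x\mapsto\chi(\overline{xy_i'})$ on $D_1$ has order zero, so it vanishes on $q$. Summing over $i$ gives $\chi(qs')=0$, and hence $\chi(q)=0$.

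Choose a separable invariant unital $D_0$ containing the $y_i$, with $q\in\Comm(D_0^G)$. Apply Lemma~\ref{lma:generic} to get $H\in C=(D_0^G)^{\otimes k}$, and set $q_1=((2q-1)_+)^{\otimes k}$. By taking ultraproducts, we find $\delta>0$ such that every representation $\pi$ of $C$ with $\|\pi(q_1)\|\geq1/2$ has a vector state in which $H$ has variance at least $\delta$. Apply Lemma~\ref{lma:windows} with $L=2$, obtaining an integer $n$ and orthogonal elements
\[e=f_1'\Big(\sum_iH_i\Big)\quad\text{and}\quad e'=f_2'\Big(\sum_iH_i\Big)\quad\text{in }C^{\otimes n}.\]
By \eqref{eq:product}, $q_2=((2q_1-1)_+)^{\otimes n}$ lies in the ideal generated by $e$. The element $b_1=b_0^{\otimes kn}$ satisfies $q_2b_1=b_1$. Choose $a$ with $\|q_2-a\|<1$ in the algebraic ideal generated by some $(e-\eta)_+$. Then $b_1=(1-q_2+a)^{-1}ab_1$ lies in this algebraic ideal. The same holds for $e'$.

Map these elements into $D^G$ using $kn$ commuting copies of $D_0$. Expanding $1-b_1$ as a telescoping sum shows that it belongs to $\cL$. By Lemma~\ref{lma:move}, there are $b\in\her(e)$ and $b'\in\her(e')$ with $1-b,1-b'\in\cL$. To make their norms small, multiply them by $1-t$, where $t$ is as in \eqref{eq:geometric} and is built from copies commuting with $b,b',e,e'$.
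\end{proof}

\begin{thm}\label{thm:towers}
The unit of $D$ is a finite sum of wandering elements.
\end{thm}
\begin{proof}
\textbf{Claim:} \emph{$1\in\cL$.}
Take $e,e',b,b'$ from Lemma~\ref{lma:twins}, and a finite set $Y$ of wandering elements whose span contains $1-b$ and $b-b'$. Choose an infinite sequence of commuting copies of these data, indicated by subscripts, and set $P_k=b_1'\cdots b_{k-1}'$. Then $\|P_k\|\to0$ geometrically, and
\[P_kb_k-P_{k+1}b_{k+1}=P_kb_k(1-b_{k+1})+P_k(b_k-b_k')b_{k+1}.\]
Summing over $k$ shows that $b_1$ is a linear combination of the finitely many convergent series
\[\sum_kP_kb_ky_{k+1},\qquad\sum_{k\text{ even}}P_ky_kb_{k+1},\qquad\sum_{k\text{ odd}}P_ky_kb_{k+1},\]
for $y\in Y$. The $k$-th term of such a series lies in $\her(a_k)$, where $a_k$ is the wandering element
\[e_1'\cdots e_{k-1}'e_ky_{k+1}\quad\text{or}\quad e_1'\cdots e_{k-1}'y_ke_{k+1},\]
respectively. If $k<k'$ occur in the same series, then in one of the copies $a_k$ has the factor $e$ while $a_{k'}$ has the factor $e'$. Since $e$ and $e'$ are invariant and orthogonal, $a_k\alpha_g(a_{k'})=0$ for all $g\in G$. Hence a convergent sum of positive multiples of the $a_k$ is wandering, and the series lies in its hereditary subalgebra. Thus $b_1\in\cL$, and so $1=(1-b_1)+b_1\in\cL$.

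It remains to remove the negative coefficients. Write $1=p_1-p_2$ with $p_1,p_2\in\cP$. Choose $\eta\in(0,1]$ with $\eta\|p_1+p_2\|\leq1$. By \eqref{eq:geometric}, there is $t\in\cP$ with $\|1-t\|\leq\eta/2$ whose summands commute with those of $p_1$ and $p_2$. Then
\[1=t\big(1-\eta(p_1+p_2)\big)+\big(\eta t+(1-t)\big)p_1+\big(\eta t-(1-t)\big)p_2.\]
Each term is an element of $\cP$ multiplied by a positive element that commutes with its summands. Hence $1\in\cP$.
\end{proof}

\section{The main theorem and applications}

We now combine the results of the previous sections.

\begin{thm}\label{thm:main}
For every finite group $G$ and every $m\geq0$ there is $d(G,m)\in\N$ with the following property. For a partial action $\alpha$ of $G$ on a separable \ca\ $A$ with $\dimnuc(A)\leq m$, the following are equivalent:
\begin{enumerate}
\item $\alpha$ is free;
\item $\dimRok(\alpha)<\infty$;
\item $\dimRok(\alpha)\leq d(G,m)$.
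\end{enumerate}
\end{thm}
\begin{proof}
Proposition~\ref{prop:necessary} shows that (2) implies (1). Conversely, if $\alpha$ is free, then Theorem~\ref{thm:towers} applies to $(\cK,\beta)$ by parts (1) and (2) of Proposition~\ref{prop:global}. Part (3) of that proposition gives $\dimRok(\alpha)<\infty$.

Suppose that no uniform bound exists. Then there are free partial actions $\alpha^{(n)}$ on separable algebras of nuclear dimension at most $m$, with $\dimRok(\alpha^{(n)})\geq n$. Their direct sum is free, and acts on a separable algebra of nuclear dimension at most $m$. It therefore has finite Rokhlin dimension. This is impossible, since Rokhlin dimension does not increase on restriction to invariant ideals \cite[Proposition~2.6]{AGG}.
\end{proof}

\begin{cor}\label{cor:typeI}
Let $\alpha$ be a partial action of $G$ on a separable type I \ca\ $A$ with $\dimnuc(A)<\infty$. Then $\dimRok(\alpha)<\infty$ if and only if the induced partial action on $\mathrm{Prim}(A)$ is free.
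\end{cor}
\begin{proof}
A violation of (F1) or (F2) yields a fixed primitive ideal, since factor representations of $A$ are multiples of irreducible ones. Conversely, a point fixed by some $g\neq1$ is fixed by a power $h$ of prime order, and lies in $\mathrm{Prim}(A_{\langle h\rangle})$. The corresponding irreducible representation is determined by its kernel, and its image contains the compact operators. It therefore violates (F2).
\end{proof}

\begin{cor}\label{cor:perm}
Let $\alpha$ be a partial action of $G$ on a separable \ca\ $A$ with $\dimnuc(A)<\infty$.
\begin{enumerate}
\item If $J$ is an invariant ideal, and the induced partial actions on $J$ and $A/J$ have finite Rokhlin dimension, then so does $\alpha$.
\item We have $\dimRok(\alpha)<\infty$ if and only if $\dimRok(\alpha|_H)<\infty$ for all subgroups $H$ of prime order.
\item If $\alpha$ is free, then $\dimnuc(A\rtimes_\alpha G)<\infty$.
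\end{enumerate}
\end{cor}
\begin{proof}
Parts (1) and (2) follow from Theorem~\ref{thm:main}, since the corresponding statements for freeness hold by Remark~\ref{rem:perm} and by definition. For (3), we have $\dimRok(\beta)<\infty$ and $\dimnuc(\cK)<\infty$, so $\cK\rtimes_\beta G$ has finite nuclear dimension \cite{HWZ,SWZ}. The algebra $A\rtimes_\alpha G\cong\cK^\beta$ is a corner in it.
\end{proof}

We close by showing that the form of Theorem~\ref{thm:main} cannot be improved in several respects.

\begin{eg}\label{eg:sharp}
(1) The antipodal action on $C(S^n)$ is free. A family of $d+1$ towers for it yields a nowhere vanishing odd map $S^n\to\R^{d+1}$, so $d\geq n$ by the Borsuk--Ulam theorem. Thus $d(\mathbb Z_2,m)\geq m$, and the free action on $\bigoplus_nC(S^n)$ has infinite Rokhlin dimension.

(2) Neither condition in Definition~\ref{df:free} can be omitted. The trivial action on $\mathcal O_2$ satisfies (F2) but not (F1). The automorphism $\bigotimes_n\Ad(\mathrm{diag}(1,\ldots,1,-1))$ of $\bigotimes_nM_{2^n}$ satisfies (F1) but not (F2).

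(3) Outer actions on $\mathcal O_\infty$ are free. However, no action of a nontrivial finite group on $\mathcal O_\infty$ has finite Rokhlin dimension with commuting towers \cite{HP}.
\end{eg}

\end{document}
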